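# Anti-invariant Classes and Torsion in the Homology of the Torelli Group

Claude

*Autonomous unpublished manuscript*

Problem 2 of Hain's list [Hai] asks whether the infinite topology of Torelli space all comes from the locus of Jacobians. More precisely, it asks whether the part of the $\mathbb Z[1/2]$-homology that is anti-invariant under $-1\in Sp(2g,\mathbb Z)$ is always finitely generated. We show that the answer is no in every genus $g\ge3$. The same construction shows that the integral homology of the Torelli group has infinitely generated torsion when $g\ge6$.

Let $S$ be a closed oriented surface of genus $g\ge2$ and let $H=H_1(S;\mathbb Z)$. The *Torelli group* $I_g$ consists of the mapping classes acting trivially on $H$. The quotient of Teichmüller space by $I_g$ is *Torelli space* $T_g$, a $K(I_g,1)$. The element $-1$ acts on $T_g$ by an involution $\iota$, with quotient the locus of Jacobians in Siegel space. We write $H_k(I_g;\mathbb Q)^-$ for the $(-1)$-eigenspace of $\iota$.

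**Theorem 1.** *Let $g\ge3$. Then $H_k(I_g;\mathbb Q)^-$ is infinite-dimensional for $2g-3\le k\le 3g-6$, and zero for $k>3g-6$.*

**Theorem 2.** *Let $g=g_1+g_2$ with $g_1,g_2\ge3$, and let $m=\gcd(2g_1-2,2g_2-2)$. Then $H_{2g-3}(I_g;\mathbb Z)$ contains a direct sum of infinitely many copies of $\mathbb Z/m$.*

The number $m$ is always even, and it equals $g-2$ when $g_1=g_2$. So for each prime $p$ there is infinitely generated $p$-torsion in some genus.

Bestvina, Bux, and Margalit [BBM] proved that $I_g$ has cohomological dimension $3g-5$, with infinitely generated top homology. Gaifullin [G1] proved that $H_k(I_g)$ has infinite rank for $2g-3\le k\le3g-6$, and Theorem 1 strengthens this. In genus $3$ the vanishing in Theorem 1 follows from Spiridonov's computation [S] of $H_4(I_3)$. There is $2$-torsion in low degrees, found by Johnson [J] and studied further by Vladimirov [Vl]. However, $H_k(I_g)$ is finitely generated for $k\le g-2$, as is $H_2(I_3)$, by [G2] and [G3]. We know of no earlier example of infinitely generated torsion.

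We use the standard bordification along separating curves; see [Har] and [ACG, Chapters X and XV]. Let $T^c_{g,n}$ be the complex manifold of stable $n$-pointed curves of compact type with a symplectic basis of homology. Let $X_{g,n}$ be its real oriented blow-up along the divisor of singular curves, and put $X_g=X_{g,0}$. This is a manifold with corners whose interior is the pointed Torelli space $T_{g,n}$. A *multicurve* is a set, possibly empty, of disjoint nonisotopic essential curves, taken up to isotopy. We need three facts.

(a) The open faces of $X_g$ correspond to the $I_g$-orbits of multicurves of separating curves. Suppose such a multicurve has $s$ curves and its complementary pieces have types $(h_j,n_j)$. Then its face is an $s$-torus bundle over $\prod T_{h_j,n_j}$.

(b) The closed face of a single curve with sides of genera $g_1,g_2$ is a circle bundle over $X_{g_1,1}\times X_{g_2,1}$. Its Euler class is $e_1+e_2$, where $e_i$ is the Euler class of the tangent line at the marked point. For $g\ge2$ the projection $\pi\colon X_{g,1}\to X_g$ is a bundle with fiber $S$, and $\partial X_{g,1}=\pi^{-1}(\partial X_g)$.

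(c) For a group $G$ acting on a complex $C$, let $H^*(G,C;A)$ be the equivariant cohomology of the pair (cone on $C$, $C$). The closed faces of Harvey's bordification of Teichmüller space are contractible, and their nerve is the curve complex. Hence $H^*(X_g,\partial X_g;A)=H^*(I_g,C_{\rm sep};A)$, where $C_{\rm sep}$ is the complex of separating curves. The same reasoning applies to $\mathcal M_{0,n}$ with any collection of boundary divisors added.

Coefficients $A$ are arbitrary local systems unless specified. We write $I_M$ for the stabilizer in $I_g$ of a multicurve $M$. A *cut system* is a multicurve of $g$ curves with connected complement.

**Proposition 1.** *$H^k(X_g,\partial X_g;A)=0$ for $k>2g-3$.*

Some preparation is needed for the proof. For a multicurve $N$, let $\sigma(N)$ be the set of nonzero homology classes of its curves, up to sign. Let $L(N)$ be their span in $H\otimes\mathbb R$. The first lemma is a relative form of the contractibility of the cycle complex of [BBM], and we prove it by the regular value method of Hatcher [Hat].

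**Lemma 1.** *Suppose $x\in H$ has intersection number zero with each curve of a multicurve $M$. Then the poset $Q$ of multicurves $N\supset M$ with $x\in L(N)$ is contractible.*

*Proof.* Represent curves by geodesics in a hyperbolic metric. The closed $1$-forms dual to $x$ that restrict to zero on the curves of $M$ form a nonempty convex set. Integrating such a form from a basepoint gives a map $f\colon S\to\mathbb R/\mathbb Z$ that is constant on each curve of $M$. If $v\notin f(M)$ is a regular value, then $M$ and the essential circles of $f^{-1}(v)$ determine an element of $Q$. In particular $Q$ is nonempty.

Let $K$ be a finite subposet of $Q$. For each simple geodesic $\gamma$ choose a dual form $\eta_\gamma=h(r)\,dr$ supported in its standard collar, where $r$ is signed distance from $\gamma$. For $N\in K$ choose a combination of the $\eta_\gamma$, $\gamma\in N$, that is dual to $x$. Extend linearly over $|K|$ and then over the cone on $|K|$, obtaining a family of maps $f_t$.

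Cover the cone by finitely many open sets $O_j$ with the following property: on $O_j$ a fixed value $v_j$ is regular, misses $f_t(M)$, and determines a fixed element $N_j\in Q$. Levels of a single map are disjoint or equal. So whenever some of the $O_j$ have a common point, the union of the corresponding $N_j$ lies in $Q$. A partition of unity now gives a map $\psi$ from the cone to $|Q|$, through the subdivided nerve of the cover.

If $t$ lies in a simplex of $|K|$ with largest vertex $N$, every regular level of $f_t$ consists of curves parallel to curves of $N$. Thus $\psi$ and the inclusion both carry this simplex into the contractible complex $|Q_{\le N}|$. They are therefore homotopic on $|K|$, and the inclusion is nullhomotopic. ∎

The next lemma is equivalent to Vautaw's description [Va] of the multitwists in $I_g$.

**Lemma 2.** *For any multicurve $N$, the tensors $v\otimes v$ with $v\in\sigma(N)$ are linearly independent.*

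*Proof.* We may assume $N$ has one curve in each class and no separating curves. Its dual graph then has no edge cut of size one or two. By Menger's theorem each edge lies on two cycles having no other edge in common; for a loop, take the loop twice. These cycles define linear functionals on $H$ whose product is nonzero on the class of the given edge and zero on the other classes. ∎

For a multicurve $M$, let $C(M)$ be the complex spanned by the curves that are disjoint from $M$, are not in $M$, and have class zero or in $\sigma(M)$.

**Lemma 3.** *If $M$ has no separating curves and $\dim L(M)=g$, then $H^k(I_M,C(M);A)=0$ for $k>3g-3-|\sigma(M)|$.*

*Proof.* Write $\sigma=\sigma(M)$. The complementary pieces of $M$ are planar, and $I_M$ preserves each curve and each piece [I, Chapter 1]. So $I_M$ maps to $\Pi=\pi_1(\mathcal M)$, where $\mathcal M$ is the product of the spaces $\mathcal M_{0,n}$ of the pieces. The kernel consists of multitwists about $M$. It acts trivially on $C(M)$, and it is free abelian of rank $|M|-|\sigma|$ by Lemma 2. By the Hochschild–Serre spectral sequence and Shapiro's lemma, it is enough to show that $H^k(\Pi,C(M);A)=0$ for $k>\dim_{\mathbb C}\mathcal M=3g-3-|M|$.

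Consider one piece, with oriented boundary classes $v_1,\dots,v_n$. A subset $J\subset\{1,\dots,n\}$ with $2\le|J|\le n-2$ determines a divisor $D_J\subset\overline{\mathcal M}_{0,n}$ and a class $v_J=\sum_{i\in J}v_i$. Call $D_J$ *allowed* if $v_J$ is zero or lies in $\sigma$. Let $U$ be the complement of the divisors that are not allowed.

Let $b$ be an integral symmetric form on $H$ with $b(v_i,v_i)=0$ for all $i$, and put
$$f_b=\prod_{i<j}(z_i-z_j)^{b(v_i,v_j)}.$$
This is Möbius invariant because $\sum v_i=0$, so it is a unit on $\mathcal M_{0,n}$. Its order along $D_J$ is $\frac12b(v_J,v_J)$. If $b(v,v)=0$ for all $v\in\sigma$ it is a unit on $U$, and a basis for these forms gives a map $\Phi\colon U\to(\mathbb C^*)^r$.

The map $\Phi$ is proper. Indeed, the divisors through a point outside $U$ correspond to curves that form a multicurve together with $M$. By Lemma 2 there is a form $b$ with $b(v,v)=0$ on $\sigma$ and $b(v,v)>0$ on the other nonzero classes of this multicurve. Then $f_b$ tends to zero at the given point.

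Next we show that $\Phi$ has finite fibers on $\mathcal M_{0,n}$; compare the Torelli theorem for stable curves in [CV]. Otherwise there is a complete irreducible curve $B\subset U$ meeting $\mathcal M_{0,n}$. Suppose $v\in\sigma$ is none of the $\pm v_i$. Choose $b$ with $b(v,v)>0$ and with zero square on the other classes of $\sigma$. Then $f_b$ is regular on $U$, hence a nonzero constant on $B$. It follows that $B$ meets only divisors with $v_J=0$ or $v_J=\pm v_i$ for some $i$.

Group the boundary circles into *blocks* according to the component of the rest of $S$ that they bound. Each block has at least two elements, since the curves of $M$ are nonseparating. Any two circles in a block are crossed by a closed curve that meets each once and misses the other circles. So in a linear relation among the $v_i$ the coefficients are constant on blocks. Thus if $B$ meets $D_J$, then $J$ or its complement is a union of blocks with at most one further element. In particular $J$ splits at most one block.

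Since $\mathcal M_{0,n}$ is affine, $B$ does meet some $D_J$. By the preceding description there are $i,j\in J$ in one block and $k,l\notin J$ in another block. The cross-ratio map $B\to\overline{\mathcal M}_{0,4}$ of these four points takes both the boundary value $ij|kl$ and interior values. It is therefore onto, and takes the value $ik|jl$. So $B$ meets a divisor that splits two blocks, a contradiction.

Now let $U$ and $\Phi$ denote the products over all pieces, and let $j\colon\mathcal M\to U$ be the inclusion. By (c),
$$H^k(\Pi,C(M);A)=H^k(U;j_!A).$$
By proper base change $R\Phi_*j_!A$ is a single sheaf. It is locally constant along the strata of an algebraic stratification, and its support has dimension at most $\dim\mathcal M$. On a Stein manifold such a sheaf has no cohomology above the dimension of its support, with no finiteness condition on the stalks [KS, Theorem 10.3.8]. ∎

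*Proof of Proposition 1.* For a finite set $\sigma$ of nonzero classes up to sign, let $P_\sigma$ be the poset of multicurves $N$ with $\sigma\subset\sigma(N)$. A prime will indicate the subposet of multicurves containing a separating curve. Put $h^k(\sigma)=H^k_{I_g}(P_\sigma,P'_\sigma;A)$. We show by downward induction on the rank of $\sigma$ that
$$h^k(\sigma)=0\quad\text{for}\quad k>2g-3-|\sigma|+\operatorname{rk}\sigma. \tag{1}$$
The case $\sigma=\emptyset$ is the proposition, since $P_\emptyset$ is a cone and $P'_\emptyset\simeq C_{\rm sep}$.

We may assume $P_\sigma$ is nonempty, so $\sigma$ is isotropic. Let $\rho(N)$ consist of the curves of $N$ whose class is zero or in $\sigma$. Then $\rho$ is a deformation retraction of $(P_\sigma,P'_\sigma)$ onto its image $(R,R')$.

Suppose $\operatorname{rk}\sigma=g$. Filter the chains of $(R,R')$ by the number of curves in the smallest vertex $M$ of a simplex. The graded pieces are sums of the chain complexes of the pairs $(R_{\ge M},R_{>M})$ with $M\notin R'$. Such a pair is the cone on $C(M)$ relative to its base, so (1) follows from Lemma 3.

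Suppose $\operatorname{rk}\sigma<g$. Choose $x\in H$ orthogonal to $\sigma$ and outside its real span $L$. Let $Q=\{N\in P_\sigma\mid x\in L(N)\}$. For $M\in R$ the poset $\{N\in Q\mid\rho(N)\supset M\}$ is contractible by Lemma 1. By Quillen's fiber lemma [Q, Proposition 1.6] we may therefore compute $h^*(\sigma)$ from $(Q,Q')$.

For $N\in Q$, consider the nonempty affine space of real combinations of the classes in $\sigma(N)-\sigma$ that are congruent to $x$ modulo $L$. The signs of the coefficients divide it into convex cells. A cell is specified by the set $\tau$ of classes with nonzero coefficient, oriented so that the coefficients are positive. Let $\mathcal B(N)$ be the poset of these sets $\tau$. It is contractible, being the face poset of a hyperplane arrangement. Let $\mathcal B$ be the union of the $\mathcal B(N)$, on which $I_g$ acts trivially.

The cell of $\tau$ has dimension
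$$d(\tau)=|\tau|-\operatorname{rk}(\sigma\cup\tau)+\operatorname{rk}\sigma,$$
so a chain $\tau_0<\dots<\tau_p$ has $p\le d(\tau_p)$. Inside $|\mathcal B|\times|Q|$ take the union of the products of such simplices with $|P_{\sigma\cup\tau_p}|$. Over an open simplex of $|Q|$ with smallest vertex $N$, this union is a product with fiber $|\mathcal B(N)|$. So it is equivalent to $|Q|$, and likewise over $|Q'|$. Filtering by the skeleta of $|\mathcal B|$ gives a spectral sequence
$$E_1^{p,q}=\prod_{\tau_0<\dots<\tau_p}h^q(\sigma\cup\tau_p)\ \Longrightarrow\ h^{p+q}(\sigma). \tag{2}$$
Since $x\notin L$, each $\sigma\cup\tau_p$ has larger rank than $\sigma$. By induction a nonzero factor has $q\le2g-3-|\sigma|+\operatorname{rk}\sigma-d(\tau_p)$. This proves (1). ∎

The proof also gives the following extension property.

$(*)$ *Let $M$ be a cut system. For each $\kappa\in H^{2g-3}(I_M,C(M);\mathbb Z)$ there is a class $\zeta\in H^{2g-3}(X_g,\partial X_g;\mathbb Z)$ with the same image in $H^{2g-3}(I_M;\mathbb Z)$.*

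To see this, note that $M$ is a minimal element of the poset $R$ for $\sigma(M)$. So $\kappa$ extends by zero to a class in $h^{2g-3}(\sigma(M))$. Now use (2) with $\sigma=\emptyset$ and with $x$ the sum of the classes of $M$, so that these classes form a vertex of $\mathcal B$. All terms of total degree $2g-2$ vanish. Hence $h^{2g-3}(\emptyset)$ maps onto $E_1^{0,2g-3}$, and in particular onto its factor $h^{2g-3}(\sigma(M))$.

**Proposition 2.** *Let $g\ge3$. For $n\ge0$ there are classes $z_n\in H_{2g-3}(X_g;\mathbb Z)$ and $\zeta_n\in H^{2g-3}(X_g,\partial X_g;\mathbb Z)$ such that*
$$\langle\zeta_n,z_n\rangle=1,\qquad\langle\zeta_n,\iota z_n\rangle\in\{0,-1\},\qquad\langle\zeta_n,z_l\rangle=\langle\zeta_n,\iota z_l\rangle=0\ \text{ for } l>n. \tag{3}$$
*Moreover there are classes $\bar z_n\in H_{2g-3}(X_{g,1};\mathbb Z)$ with $\pi_*\bar z_n=z_n$ and $e\cap\pi^!z_n=(2-2g)\bar z_n$.*

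Here $\pi^!$ takes a cycle to its full preimage. It is adjoint to integration along the fiber, written $\pi_!$.

*Proof.* Let $M$ be a cut system with classes $a_1,\dots,a_r,c,c'$, where $r=g-2$. Label the $2g$ boundary circles of its complement so that $v_1,\dots,v_{2g}$ is the sequence
$$a_1,\dots,a_r,\ c,\ c',\ -a_r,\dots,-a_1,\ -c,\ -c'.$$
Choose an integral symmetric form $b$ on $H$ for which each class of $M$ has square zero and
$$b(a_i,a_j)=1\ \ (i\ne j),\qquad b(a_i,c)=1,\qquad b(a_i,c')=-1,\qquad b(c,c')=1.$$

We claim that $m_J=\frac12b(v_J,v_J)$ is positive for every cyclic interval $J$ with $2\le|J|\le2g-2$. Passing to the complement if necessary, we may assume $J$ contains at most two of $\pm c,\pm c'$. The $a_i$ that survive in $v_J$ all have the same sign; let $s$ be their number. There are four cases.

- If $J$ contains none of $\pm c,\pm c'$, then $m_J=\binom s2$ with $s\ge2$.
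- If it contains one of them, then $m_J=\binom s2+s$ with $s\ge1$.
- If it contains $c,c'$ or $-c,-c'$, then $m_J=\binom s2+1$.
- If it contains $c',-c$ or $-c',c$, then $m_J=\binom r2+2r-1$.

This proves the claim. In particular none of these divisors $D_J$ is allowed.

By Lemma 2 the group $I_M$ injects into $\Pi=\pi_1(\mathcal M_{0,2g})$. Let $\widetilde{\mathcal M}$ be the corresponding cover of the real oriented blow-up of $\overline{\mathcal M}_{0,2g}$ along its whole boundary.

The mapping classes fixing the oriented curves of $M$ are generated by twists about curves with classes $v\in L(M)$. Their action on $H$ is recorded by an additive homomorphism to $H\otimes H$ that sends such a twist to $v\otimes v$. Hence $I_M$ contains $[\Pi,\Pi]$. The winding number of $f_b$ along the loop of such a twist is $\frac12b(v,v)$, up to a universal sign. So the winding number vanishes on $I_M$, and $\theta=\arg f_b$ is a single-valued continuous function on $\widetilde{\mathcal M}$.

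A hyperelliptic involution reversing each curve of $M$ induces an involution $\iota$ of $\widetilde{\mathcal M}$. It is compatible with the action of $\iota$ on $H_*(I_g)$, and it covers the relabeling $v\mapsto-v$. The relabeling preserves $f_b$ up to sign, so $\theta\circ\iota-\theta$ is constant. Since $\iota^2=1$, the constant is zero.

The configurations of $2g$ real points in the given cyclic order form an open cell of dimension $2g-3$. Its closure in the blow-up is an associahedron, a simple polytope whose facets lie over the divisors $D_J$ for the cyclic intervals $J$. We call the lifts to $\widetilde{\mathcal M}$ of such closed cells, for all cyclic orders, *chambers*. Distinct chambers are disjoint. Fix a chamber $K$ for the given order, and normalize $\theta$ to be zero on $K$.

Let $t_J$ be the deck transformation given by a positive turn around $D_J$. It raises $\theta$ by $2\pi m_J$. For a face $F$ of $K$, including $K$ itself, let $\mathcal J(F)$ index the facets containing $F$. Rotating $F$ around the corresponding divisors sweeps out a cell $F\times[0,2\pi]^{\mathcal J(F)}$. With suitable orientations,
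$$z=\sum_F\ \prod_{J\notin\mathcal J(F)}(1-t_J)\cdot\bigl(F\times[0,2\pi]^{\mathcal J(F)}\bigr)$$
is a cycle, the product being over facets of $K$. Each boundary term coming from a facet of $F$ cancels the two ends of the extra interval in the cell of that facet. This is the classical regularization of $K$, with denominators cleared [AK, §3.2].

Since all $m_J$ are positive, $\theta\ge0$ on $z$. The chamber $K$ occurs in $z$ with coefficient $1$. Every other chamber in $z$ has $\theta>0$, and the remaining cells lie in $\partial\widetilde{\mathcal M}$.

We now push $K$ off itself, as in the computation of twisted intersection numbers in [KY]. Near a boundary point of $K$ take real local equations $u_J\ge0$ for the facets, and the vector field $-\sum u_J\,\partial/\partial u_J$. Patch these to a logarithmic vector field $\xi$ on $K$ with isolated interior zeros. It points outward near $\partial K$, so its total index is $\chi(K)=1$. The derivative of $\log|f_b|$ along $\xi$ is negative on $\partial K$, again because the $m_J$ are positive.

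Let $K'$ be a small displacement of $K$ in the normal direction $i\xi$. By the Cauchy–Riemann equations, $\theta<0$ on $\partial K'$. The disk $K'$ has intersection number $\pm1$ with $K$, and we orient it to make this $1$. It misses all other chambers, and it misses the part of the boundary over the allowed divisors. Intersection with $K'$ is thus a class in $H^{2g-3}(I_M,C(M);\mathbb Z)$.

Let $t$ be one of the $t_J$. Let $z_n$ be the image of $t^nz$ in $H_{2g-3}(I_g)$, and let $\zeta_n$ be obtained from $t^nK'$ by $(*)$. For $l\ge n$, the values of $\theta$ show that $t^nK'$ misses the boundary cells of $t^lz$ and of $\iota t^lz$. So its intersection number with either cycle is the coefficient of the chamber $t^nK$ in that cycle. This is zero for $l>n$, and it is $1$ for $t^nz$.

In $\iota t^nz$ the only chamber at the level of $t^nK$ is $\iota t^nK$. If $g\ge4$ this is a different chamber, since relabeling changes the neighbors of $c$ from $a_r,c'$ to $a_1,c'$. If $g=3$, relabeling preserves the three-dimensional cell of real configurations. Its fixed set there consists of the centrally symmetric hexagons and has dimension two, so it reverses orientation. This proves (3).

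For the last statement, observe that the formula for $z$ already defines a cycle in the universal abelian cover. So $z_n$ comes from $[\Pi,\Pi]$. Let $G\cong\Pi\times\mathbb Z^{2g}$ be the mapping class group of the complement of a neighborhood of $M$, fixing the boundary. Then $[G,G]\cong[\Pi,\Pi]$, and $G$ acts on $S$ fixing a disk $D$.

Consider nonvanishing vector fields on $S-\operatorname{int}D$ with fixed boundary values. The homotopy class of such a field is determined by its winding number function $\phi$. The twist about $\gamma$ changes $\phi(\alpha)$ by $(\alpha\cdot\gamma)\phi(\gamma)$ [HJ]. Hence twists about curves with algebraic intersection zero act by commuting transformations, and $[G,G]$ fixes every homotopy class.

The space of fields in one homotopy class is contractible. So the $S$-bundle over the classifying space of $[G,G]$ has a vertical vector field that vanishes only along the section $s_D$ at the center of $D$, with index $2-2g$. Thus $e$ is $2-2g$ times the class dual to $s_D$. We take $\bar z_n$ to be the image of our cycle under $s_D$. ∎

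*Proof of Theorem 1.* Consider an open face of $X_g$ whose multicurve has $n_0$ complementary pieces of genus $0$, $n_1$ of genus $1$, and $n_2$ of genus at least $2$. Define its *weight* to be $w=n_1+2n_2-2$. The weight does not decrease when curves are added. So the union $Z_p$ of the faces of weight greater than $p$ is closed. For $g\ge3$ we have $Z_0=\partial X_g$ and $Z_{g-2}=\emptyset$.

Forgetting the nodes maps the closure of the face properly to the product of the compact type Torelli spaces of the pieces of positive genus. A piece of genus $1$ contributes an upper half plane. By (a), the open face is a bundle over the locus of smooth curves in this product, with fiber a manifold of dimension
$$5(n_0+n_1+n_2-1)-2n_1-6n_0.$$
By Proposition 1, the product has cohomological dimension at most $2(g-n_1)-3n_2$ relative to its boundary. By the Leray spectral sequence, the closed face has cohomological dimension relative to its boundary at most the sum of these two numbers, which is $2g-3+w-n_0$. Filtering by the codimension of faces, we obtain
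$$H^k(X_g,Z;A)=0\quad\text{for } k>2g-3+p \tag{4}$$
whenever $Z$ is a closed union of faces containing $Z_p$.

Let $k=2g-3+p$. Suppose we have classes $z_n\in H_k(X_g)$ and $\zeta_n\in H^k(X_g,Z_p)$ satisfying (3). We produce such classes for $g+1$ and $p+1$, using Mess's unit tangent bundle construction [M].

Let $Y\subset X_{g+1}$ be the closed face of a curve cutting off a torus. By (b) there is a bundle $q\colon Y\to X_g\times X_{1,1}$ whose fiber is a closed oriented $3$-manifold, and $X_{1,1}$ is contractible. The extra torus raises weights by one, so $Y\cap Z_{p+1}$ is the preimage of $Z_p$. Consider the maps
$$H^{k+3}(X_{g+1},Z_{p+1})\longrightarrow H^{k+3}(Y,Y\cap Z_{p+1})\xrightarrow{\ q_!\ }H^k(X_g,Z_p).$$
The first is onto by (4) for the pair $(X_{g+1},Y\cup Z_{p+1})$. The second is onto by (4) for $(X_g,Z_p)$ and the spectral sequence of $q$. Lift the $\zeta_n$ through both maps, and replace $z_n$ by $q^!z_n$. The involution $\iota$ commutes with $q$ and preserves the orientation of the fibers, since it acts holomorphically before blowing up. So (3) still holds.

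Start with Proposition 2 in genus $h$, where $3\le h\le g$, and take $g-h$ such steps. We obtain classes in $H_{3g-3-h}(I_g)$ satisfying (3). The anti-invariant classes $z_n-\iota z_n$ pair with the $\zeta_n$ by a triangular matrix with nonzero diagonal, so they are linearly independent. As $h$ varies, this covers all degrees from $2g-3$ to $3g-6$.

By (4) there is no cohomology above degree $3g-5$. In that degree the only faces that contribute are those whose pieces all have genus $1$ or $2$. The involution preserves each such face and acts trivially on the base of its fibration. The contribution of the face is the top relative cohomology of the base times the orientation class of the fiber, and $\iota$ fixes both. Hence $\iota$ acts trivially on $H^{3g-5}(I_g;\mathbb Q)$, and so on the homology. ∎

*Proof of Theorem 2.* Let $z_n,\bar z_n,\zeta_n$ be the classes of Proposition 2 in genus $g_1$. Let $z',\bar z',\zeta'$ be those with $n=0$ in genus $g_2$. Put $W=X_{g_1,1}\times X_{g_2,1}$, and let $q\colon Y\to W$ be the circle bundle in (b), so $Y$ is a closed face of $X_g$. Define
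$$y_n=\frac{2g_1-2}{m}\ \bar z_n\times\pi^!z'+\frac{2g_2-2}{m}\ \pi^!z_n\times\bar z'\ \in\ H_{2g-4}(W;\mathbb Z).$$
By Proposition 2,
$$m\,y_n=-(e_1+e_2)\cap(\pi^!z_n\times\pi^!z').$$
The Gysin sequence shows that $m\,q^!y_n=0$. Let $w_n$ be the image of $q^!y_n$ in $H_{2g-3}(X_g;\mathbb Z)$. It remains to detect these classes modulo $m$.

By Proposition 1 and the spectral sequence of $\pi$, the pair $(X_{g_i,1},\partial X_{g_i,1})$ has no cohomology above degree $2g_i-1$. In that degree $\pi_!$ is an isomorphism onto $H^{2g_i-3}(X_{g_i},\partial X_{g_i})$. Let $u_n$ and $u'$ be the classes with $\pi_!u_n=\zeta_n$ and $\pi_!u'=\zeta'$. Then $e_1u_n=0$ and $e_1\pi^*\zeta_n=(2-2g_1)u_n$, and similarly for $u'$.

Choose integers $\lambda,\mu$ with $\lambda(2g_1-2)+\mu(2g_2-2)=m$, and put
$$\eta_n=\lambda\,\pi^*\zeta_n\times u'+\mu\,u_n\times\pi^*\zeta'\ \in\ H^{2g-4}(W,\partial W;\mathbb Z).$$
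Then
$$(e_1+e_2)\,\eta_n=-m\,u_n\times u',\qquad\langle\eta_n,y_l\rangle=\pm\langle\zeta_n,z_l\rangle.$$
In the second formula the two contributing terms carry the same sign, since all the factors have odd degree.

By the first formula and the Gysin sequence, the reduction of $\eta_n$ modulo $m$ equals $q_!\tilde\eta_n$ for some $\tilde\eta_n\in H^{2g-3}(Y,\partial Y;\mathbb Z/m)$. Extend $\tilde\eta_n$ by zero to $\partial X_g$. It extends further to $X_g$, because $H^{2g-2}(X_g,\partial X_g;\mathbb Z/m)=0$ by Proposition 1. The value of this extension on $w_l$ is $\pm\langle\zeta_n,z_l\rangle$, which is $\pm1$ for $l=n$ and zero for $l>n$.

Thus in any relation $\sum c_lw_l=0$, every coefficient is divisible by $m$, by induction on $l$. The classes $w_n$ therefore generate a direct sum of infinitely many copies of $\mathbb Z/m$. ∎
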